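# The vortex filament equation is globally well-posed for rectifiable curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vortex filament equation has a unique global weak solution, depending continuously on the data, for every closed curve of finite length without backtracking. No regularity of the tangent is assumed. We deduce that the periodic Schrödinger map equation into $\mathbb S^2$ is unconditionally globally well-posed in the scaling-critical space $H^{1/2}$, which is sharp. We also prove the Talbot effect for closed polygons predicted by Jerrard–Smets and de la Hoz–Vega.

## 1. Introduction

Let $\mathbb T=\mathbb R/L\mathbb Z$ with $L=2\pi$. The vortex filament equation for a closed curve is
$$\gamma_t=\gamma_x\times\gamma_{xx},\qquad |\gamma_x|=1. \tag{VF}$$
The tangent $S=\gamma_x$ solves the Heisenberg model, or Schrödinger map equation,
$$S_t=(S\times S_x)_x,\qquad |S|=1. \tag{SM}$$
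Hasimoto's transformation relates smooth solutions to the focusing cubic NLS. Anco and Asadi [AA] develop this correspondence and its integrable structure for Hermitian symmetric spaces.

The Hamiltonian of (VF) is the length, so its natural phase space consists of rectifiable curves. Such curves have no Hasimoto variable in general. We show that the spectral problem behind the correspondence nevertheless solves the Cauchy problem for them.

### Previous results

* Equation (SM) is globally well-posed in $H^k$ for $k\ge2$ and has global distributional solutions in $L^\infty_tH^1_x$. See [SSB, ZGT, CSU, NSVZ] and the review in [JS1]. Jerrard and Smets note in [JS1] that these finite-energy solutions are not known to be unique or to conserve energy, and we know of no later proof. The scaling-critical space is $H^{1/2}$. It corresponds to $H^{-1/2}$ for NLS, just outside the range $s>-1/2$ of the sharp theorem on the line [HKV].

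* Jerrard and Smets [JS2] constructed varifold solutions of (VF) for rectifiable data and proved weak–strong uniqueness. They left open whether limits of smooth flows develop oscillations. In [JS1] they proved that the flow of (SM) is continuous in $L^2$, modulo translations of $x$, at data in $H^3$. Without this quotient they showed that it is discontinuous for the weak topology of $H^{1/2}$, and hence in $H^s$ for $0\le s<1/2$.

* Banica and Vega constructed solutions for one corner and for infinite polygonal lines with decaying angles, unique within an ansatz class (see the survey [BV]). Closed polygons lie outside that theory. *Assuming uniqueness*, de la Hoz and Vega [HV] derived that a regular polygon becomes a skew polygon at rational times, as the simulations of Jerrard and Smets had suggested. The angle of these formal solutions was computed in [CH].

### Definitions

Let $X=L^2(\mathbb T;\mathbb S^2)$. Let $\mathcal C$ be the set of Lipschitz curves $\gamma:\mathbb T\to\mathbb R^3$ with $\gamma'\in X$, with the $H^1$ topology. On $\mathcal C$ this is the topology of uniform convergence. Smooth elements are dense in both spaces. We write $\tau_cS=S(\cdot+c)$. The quotients $X/\mathbb T$ and $\mathcal C/\mathbb T$ by these translations forget only the origin of arclength.

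Following Hambly and Lyons [HL], a path $\gamma:[p,q]\to\mathbb R^3$, $p<q$, is *tree-like* if there is a continuous *height function* $\chi\ge0$ with $\chi(p)=\chi(q)=0$ and
$$|\gamma(y)-\gamma(x)|\le\chi(x)+\chi(y)-2\min_{[x,y]}\chi\qquad(x\le y). \tag{1}$$
Such a path returns to its starting point by retracing its steps. We call $S\in X$, and its primitive $\gamma:\mathbb R\to\mathbb R^3$, **reduced** if no subarc of $\gamma$ is tree-like.

A unit-speed tree-like path has arbitrarily short tree-like subarcs, and these are closed. Indeed, $\chi$ is constant on no interval, so the component of $\{\chi>\max\chi-\epsilon\}$ around a maximum point shrinks to that point. Hence *every locally injective curve is reduced*. This covers all rectifiable Jordan curves, all polygons with no reversing corner, and all tangents in $H^{1/2}$ (see Lemma 7).

A *connection* is a smooth 1-form $A$ on $\mathbb R^3$ with values in complex square matrices of any size. For $\gamma\in\mathcal C$, let $T_A(y,x)$ solve $\partial_yT_A=A_{\gamma(y)}(S(y))T_A$ with $T_A(x,x)=1$. Put
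$$M_A(x)=T_A(x+L,x),\qquad W_A=\operatorname{tr}M_A(x).$$
Define the curvature $\Phi$ and the Lipschitz function $\omega_A:\mathbb T\to\mathbb C^3$ by
$$\Phi(e\times f)=dA(e,f)-[A(e),A(f)],\qquad \omega_A(x)\cdot e=\operatorname{tr}\big(M_A(x)\Phi_{\gamma(x)}(e)\big).$$
Duhamel's formula and an integration by parts, using $M_A'=[A(S),M_A]$, give the variation of $W_A$ under a periodic displacement $\xi$ of the curve:
$$DW_A[\xi]=\int_{\mathbb T}\omega_A\cdot(\xi\times S)\,dx. \tag{2}$$
For a smooth solution of (VF) we have $\gamma_t\times S=S_x$. Therefore
$$W_A(\gamma(t))-W_A(\gamma(0))=\int_0^tQ_A(\gamma(s))\,ds,\qquad Q_A:=-\int_{\mathbb T}\omega_A'\cdot S\,dx. \tag{3}$$
Both $W_A$ and $Q_A$ are continuous on $\mathcal C/\mathbb T$. If $A$ has constant coefficients, they depend only on $S$. In that case they are defined, and (2) holds, for every $S\in L^\infty(\mathbb T;\mathbb R^3)$.

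**Definition.** Let $I\ni0$ be an interval. A *weak solution of* (VF) is a locally bounded Borel map $I\to\mathcal C/\mathbb T$ satisfying (3) for every connection. A *weak solution of* (SM) is a Borel map $I\to X/\mathbb T$ satisfying (3) for every constant connection.

For scalar connections, (3) is the identity on which [JS2] is based:
$$\frac d{dt}\int Y(\gamma)\cdot S\,dx=-\int D(\operatorname{curl}Y)(\gamma):S\otimes S\,dx. \tag{4}$$
Identity (4) alone allows strands to reconnect, so it cannot give uniqueness in general. Matrix connections also record the order in which the curve is traversed.

### New results

**Theorem A.** *Let $S_0\in X$ be reduced.*

1. *Equation (SM) has a global weak solution with datum $S_0$, and every weak solution with this datum is a restriction of it. The solution is continuous, stays reduced, and has precompact orbit in $X/\mathbb T$.*
2. *If reduced data $S_0^n$ converge to $S_0$ in $L^2$, the solutions converge in $X/\mathbb T$, locally uniformly in time. In particular, the classical solutions issued from any smooth approximation of $S_0$ converge to the same limit.*
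3. *Existence, uniqueness, continuity in time and continuous dependence also hold for (VF) in $\mathcal C/\mathbb T$, for every reduced $\gamma_0\in\mathcal C$.*

Thus limits of smooth flows are unit-speed curves of constant length, and no oscillations form. The quotient is necessary by [JS1]. Reducedness cannot simply be dropped (§5).

**Theorem B.** *Let $\frac12\le s\le1$. For every $S_0\in H^s(\mathbb T;\mathbb S^2)$, equation (SM) has a distributional solution in $C(\mathbb R;H^s)$, and $(t,S_0)\mapsto S(t)$ is continuous in $H^s$. On any interval $I\ni0$, it is the only distributional solution in $L^2_{\rm loc}(I;H^{1/2})$ with this datum. Its orbit is precompact in $H^s$ if $s<1$, and its energy is conserved if $s=1$.*

No quotient is taken here. By [JS1], the exponent $\frac12$ is optimal.

Call $S\in X$ an *$m$-gon* if some translate of it is constant on each interval $(2\pi j/m,2\pi(j+1)/m)$. Straight angles are allowed, so this includes all polygons with commensurable sides.

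**Theorem C.** *Let $p\in\mathbb Z$ and $q\in\mathbb N$ be coprime.*

1. *If $S_0$ is a reduced $m$-gon, then $S(\pi p/(mq))$ is an $mq$-gon.*
2. *Let $\gamma_0$ be the regular planar $m$-gon, $m\ge3$, and let $t=2\pi p/(m^2q)$. Put $q'=q$ for odd $q$ and $q'=q/2$ for even $q$. Then $\gamma(t)$ is an equilateral polygon with exactly $mq'$ sides. All its exterior angles equal $\rho$, where $\cos(\rho/2)=\cos^{1/q'}(\pi/m)$. Up to a translation and a constant factor, its Hasimoto variable is*
$$\sum_{k\in\mathbb Z}e^{imkx-im^2k^2t}.$$

Part 2 is the description conjectured in [HV].

### Method and credit

We show that the spectrum of a reduced curve determines its length. This makes isospectral sets strongly compact. On such a set, a Bäcklund transformation with a large parameter is a consistent time step for (VF), and it maps solutions to solutions. Every weak solution is therefore the limit of the same iteration.

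This is a discrete relative of the commuting-flows method of Killip and Vişan [KV]. The algebra in Lemma 4 is classical; see [BLPT] for its geometry, and [Ho, PSW] for Bäcklund transformations as time discretizations. Recovering length from a hyperbolic development is an idea of [HL]. Lemma 1 is a form of the length conjecture for signatures, which Medwed [Me] recently proved by other means. We need it for one specific development and prove that directly. The use of Galilean invariance in §7 follows [HV].

Besides textbook facts, we use two published results:

* Smooth data have unique global smooth solutions [SSB, ZGT].
* All iterated integrals of a tree-like path of bounded variation vanish [HL].

## 2. The spectrum determines the length

For $e\in\mathbb R^3$ let $\hat e=\sum e_j\sigma_j$, with the Pauli matrices, so that $\hat e\hat f=e\cdot f+i\,\widehat{e\times f}$. For the connection $A(e)=\frac\lambda2\hat e$, write $T(y,x;\lambda)$, $M(x;\lambda)$ and $\Delta(\lambda)$ for $T_A$, $M_A$ and $W_A$. These are entire in $\lambda$ and continuous in $S$. Moreover $\det T=1$,
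$$T(-\bar\lambda)=(T(\lambda)^*)^{-1},\qquad 1\le\|T(y,x;\lambda)\|\le\exp\Big|\tfrac12\operatorname{Re}\lambda\int_x^y|S|\Big|. \tag{5}$$
Throughout, $z=a+ib$ with $a>0$. Let $\Sigma_\pm=\{z:\pi/6\le\mp\arg z\le\pi/3\}$.

**Lemma 1.** *For a unit-speed path $\gamma$ on an interval, put*
$$d_z(x,y)=\tfrac2a\log\|T(y,x;z)\|,\qquad d=\sup_{a>0}d_z .$$

*(a) For any finite set of pairs $(x,y)$, each of $\Sigma_\pm$ contains a sequence $z_j\to\infty$ along which $d_{z_j}\to d$ on these pairs.*

*(b) The function $d$ is a pseudometric with $|\gamma(x)-\gamma(y)|\le d(x,y)\le|x-y|$, and*
$$d(x,y)+d(u,w)\le\max\{d(x,u)+d(y,w),\ d(x,w)+d(y,u)\}. \tag{6}$$

*(c) If $\gamma$ has no tree-like subarc, then $d(x,y)=|x-y|$.*

*Proof.* (a) Fix a pair. By (5), $d\le|x-y|$. The function $d\operatorname{Re}z-2\log\|T(z)\|$ is continuous, superharmonic and nonnegative in the closed right half-plane. The Poisson kernel of the half-disc of radius $r$, on its circular arc, is
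$$\frac{r^2-|z|^2}{2\pi}\Big(\frac1{|re^{i\theta}-z|^2}-\frac1{|re^{i\theta}+\bar z|^2}\Big).$$
For $r\ge2|z|$ this is at least $c\,a\cos\theta/r$, with $c>0$ absolute. Hence
$$d-d_z\ge c\int_{-\pi/2}^{\pi/2}(d-d_{re^{i\theta}})\cos^2\theta\,d\theta\qquad(r\ge2|z|).$$
The left side can be made arbitrarily small, so the integral tends to $0$ as $r\to\infty$. Its integrand is nonnegative. Summing over the pairs gives (a).

(b) As $z\downarrow0$, we have $T=1+\frac z2\int_x^y\hat S+O(z^2)$, so $d_z\to|\gamma(y)-\gamma(x)|$. Next, fix $x_0$. Then $a\,d_z(x,y)$ is the distance between the classes of $T(x_0,x;z)$ and $T(x_0,y;z)$ in hyperbolic space $SL_2(\mathbb C)/SU(2)$. That space is Gromov hyperbolic, so $d_z$ is a pseudometric satisfying (6) up to an error $O(1/a)$. Now apply (a).

(c) Let $\chi=d(x_0,\cdot)$ and $(x|y)=\frac12(\chi(x)+\chi(y)-d(x,y))$. Inequality (6) gives $(x|y)\ge\min\{(x|u),(u|y)\}$. Also $(u|u')\ge\chi(u)-|u-u'|$. Using fine partitions of $[x,y]$, we get $(x|y)\ge\min_{[x,y]}\chi$. With (b), this shows that $\chi$ satisfies (1).

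Suppose $\chi(u)>\chi(u')=:c$ for some $x_0<u<u'$. The component of $\{\chi>c\}$ containing $u$ lies in $[x_0,u']$, and $\chi-c$ is a height function on its closure. This is excluded.

So $\chi$ is nondecreasing to the right of $x_0$, and there (1) reads $|\gamma(y)-\gamma(x)|\le\chi(y)-\chi(x)$. Summing over partitions shows that $\chi(y)$ is at least the length $y-x_0$. ∎

For $S\in X$, let $\mu(z)\ge1$ be the spectral radius of $M(x;z)$. Define the *defect*
$$\delta_z(S)=2L-\tfrac4a\log\mu(z)\in[0,2L].$$
It is a continuous function of $\Delta(z)$.

**Lemma 2.** *(a) If $S$ is reduced, each of $\Sigma_\pm$ contains a sequence $z_j\to\infty$ with $\delta_{z_j}(S)\to0$. Conversely, $\inf_z\delta_z(S)=0$ implies that $S$ is reduced.*

*(b) If $S_1,S_2$ are reduced and $M_1(0;\cdot)=M_2(0;\cdot)$, then $S_1=S_2$.*

*Proof.* (a) Lemma 1, applied to the pair $(0,2L)$, gives $z_j$ with $\|M^2\|=e^{a_j(L-o(1))}$. Since $M^2=\Delta M-1$ and $\|M\|\le e^{a_jL/2}$, we obtain $2\mu\ge|\Delta|\ge e^{a_j(L/2-o(1))}$.

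If $S$ is not reduced, it has a tree-like subarc of some length $\epsilon\in(0,L)$. By [HL], $T=1$ across this subarc. Then (5) gives $\delta_z\ge2\epsilon$ for all $z$.

(b) Let $\gamma$ on $[0,2L]$ have tangent $S_1(x)$ for $x<L$ and $-S_2(2L-x)$ for $x>L$. Then $T(2L,0;\cdot)=1$, so $d(0,2L)=0$. For $x\in[0,L]$ and $y=2L-x$, Lemma 1(c) on each half gives
$$d(0,x)=d(0,y)=x,\qquad d(x,L)=d(y,L)=L-x,\qquad d(0,L)=L.$$
Now (6) gives $d(x,y)=0$. Thus $\gamma(x)=\gamma(2L-x)$, and differentiating gives $S_1=S_2$. ∎

Let $\phi\ne0$ solve $\phi'=\frac z2\hat S\phi$. Write the orthogonal projection onto $\phi$ as $P=\frac12(1+\hat v)$, with $|v|=1$. Differentiation gives
$$v'=a\big(S-(S\cdot v)v\big)+b\,v\times S,\qquad(\log|\phi|^2)'=a\,S\cdot v. \tag{7}$$
If $\mu(z)>1$, choose $\phi$ in the expanding eigenline of $M(x;z)$. The resulting field $v=v_z$ is periodic, and (7) gives
$$\|S-v_z\|_2^2=\delta_z(S),\qquad |v_z'|=|z|\,|v_z\times S|\le|z|\,|S-v_z|. \tag{8}$$

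Let $\operatorname{Iso}(S)$ be the set of elements of $X$ with the same function $\Delta$ as $S$.

**Lemma 3.** *Suppose $S_n\to S$ in $X$, $S$ is reduced, and $\tilde S_n\in\operatorname{Iso}(S_n)$. Then $(\tilde S_n)$ is precompact in $X$, with limit points in $\operatorname{Iso}(S)$. The set $\operatorname{Iso}(S)$ is compact and consists of reduced elements.*

*Proof.* Given a small $\epsilon>0$, choose $z$ with $\delta_z(S)<\epsilon^2$. For large $n$, $\delta_z(\tilde S_n)=\delta_z(S_n)<\epsilon^2$. By (8), $\tilde S_n$ lies within $\epsilon$ of the compact set of $|z|$-Lipschitz unit fields. So the sequence is totally bounded. The rest follows from continuity of $\Delta$ and Lemma 2(a). ∎

## 3. A Bäcklund transformation is a time step

When $\mu(z)>1$, put
$$\ell=2\operatorname{Re}\frac1z,\qquad h=\operatorname{Im}\frac1{z^2},\qquad B_zS=S-\ell v_z',$$
$$g(x;\lambda)=(1-\lambda/z)P(x)+(1+\lambda/\bar z)(1-P(x)).$$
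The map $B_z$ is continuous and commutes with translations and rotations. By (8), $\|B_zS-S\|_2\le2\delta_z^{1/2}$. In $\Sigma_\pm$ we have $\frac12|z|^{-2}\le\pm h\le|z|^{-2}$.

**Lemma 4.** *(a) The field $\tilde S=B_zS$ lies in $X$, and $\tilde T(y,x;\lambda)g(x;\lambda)=g(y;\lambda)T(y,x;\lambda)$. In particular $\tilde S\in\operatorname{Iso}(S)$.*

*(b) $B_z$ maps smooth solutions of (SM) to smooth solutions.*

*(c) $B_zB_{z'}=B_{z'}B_z$ wherever $\mu(z),\mu(z')>1$.*

*Proof.* Write $g=1-\lambda N$, where $N=(a\hat v-ib)/|z|^2$ is a multiple of a unitary matrix. The determinant $(1-\lambda/z)(1+\lambda/\bar z)$ has simple zeros $\zeta=z,-\bar z$. At each of them, $\ker g(x;\zeta)$ is the expanding eigenline of $M(x;\zeta)$. For $\zeta=-\bar z$ this follows from (5).

(a) Let $U=\frac\lambda2\hat S$. The kernel of $g(\zeta)$ is spanned by a solution of $\phi_x=U(\zeta)\phi$. Differentiating $g\phi=0$ shows that $g_x+gU$ annihilates this kernel, which is the range of the residue of $g^{-1}$.

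Hence $\tilde U=(g_x+gU)g^{-1}$ is a polynomial in $\lambda$. It vanishes at $0$ and is $O(\lambda)$ at infinity. Expanding at these two points gives
$$\tilde U=\tfrac\lambda2(\hat S-2N_x)=\tfrac\lambda2N\hat SN^{-1}.$$
Since $2N_x=\ell\hat v'$, this proves (a).

(b) Equation (SM) is the zero-curvature equation $U_t-V_x+[U,V]=0$, with
$$V=\tfrac\lambda2\widehat{S\times S_x}-\tfrac{i\lambda^2}2\hat S.$$
Thus $M_t=[V,M]$, and the expanding eigenlines are also spanned by solutions of $\phi_t=V(\zeta)\phi$. The argument of (a) gives
$$\tilde V:=(g_t+gV)g^{-1}=\tfrac\lambda2\hat\eta-\tfrac{i\lambda^2}2\hat{\tilde S},\qquad \eta=S\times S_x-\ell v_t.$$
Zero curvature for $(\tilde U,\tilde V)$ says that $\tilde S_t=\eta_x$ and $\tilde S\times\eta=-\tilde S_x$. Comparing the $\lambda^3$ coefficients in $\operatorname{tr}\tilde V^2=\operatorname{tr}V^2+O(\lambda^2)$ gives $\eta\cdot\tilde S=0$. Hence $\eta=\tilde S\times\tilde S_x$.

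(c) Let $z\ne z'$. The two compositions are given by quadratic gauge matrices with invertible leading coefficients and value $1$ at $\lambda=0$. Their determinants have the same four simple zeros. At each zero $\zeta$, both kernels equal the expanding eigenline of $M(x;\zeta)$. The quotient of the two matrices is therefore entire and bounded, so it equals $1$. ∎

**Lemma 5.** *For every constant connection $A$,*
$$|W_A(B_zS)-W_A(S)-hQ_A(S)|\le C_A|z|^{-2}\big(|z|^{-1}+\delta_z(S)^{1/2}\big). \tag{9}$$
*The constant $C_A$ is independent of $S$ and $z$, and is locally bounded in $A$.*

*Proof.* Write $\delta=\delta_z(S)$ and $S_r=S-r\ell v'$ for $0\le r\le1$. Then $|S_r|\le1$ by convexity. From (7), $|z|^2\,v\times S=a\,v\times v'+b\,v'$. Hence
$$-\ell v\times S_r=(r-\tfrac12)\ell^2\,v\times v'+h\,v'.$$
Let $\omega_r$ be $\omega_A$ computed for $S_r$. By (2),
$$W_A(B_zS)-W_A(S)=\int_0^1\!\!\int_{\mathbb T}\omega_r\cdot\Big((r-\tfrac12)\ell^2\,v\times v'+h\,v'\Big)dx\,dr. \tag{10}$$

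Duhamel's formula gives
$$\partial_rM_A(x)=-\ell\int_x^{x+L}T_A(x+L,y)A(v'(y))T_A(y,x)\,dy.$$
After an integration by parts this is $O(\ell)$. Using $M_A'=[A(S_r),M_A]$, we obtain
$$\|\omega_r-\omega_0\|_\infty\le C\ell,\qquad\|\omega_r'-\omega_0'\|_2\le C(\ell+\delta^{1/2}).$$

Since $\int_0^1(r-\frac12)\,dr=0$, we may replace $\omega_r$ by $\omega_r-\omega_0$ in the first term of (10). By (8), that term is $O(\ell^3\|v'\|_1)=O(|z|^{-2}\delta^{1/2})$. The second term equals
$$-h\int_0^1\!\!\int_{\mathbb T}\omega_r'\cdot v\,dx\,dr=hQ_A(S)+O\big(|h|(\ell+\delta^{1/2})\big).\qquad∎$$

## 4. Observables

We need test functionals that are stable under $B_z$. For a finite set $\Lambda\subset\mathbb C$ and an integer $k\ge0$, let
$$J(x)=\big(\partial_\lambda^rM(x;\lambda)\big)_{\lambda\in\Lambda,\ r\le k}.$$
This takes values in a ball, independent of $S\in X$, of a finite-dimensional real vector space $\mathcal E$. An *observable* is a function
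$$F(S)=\int_{\mathbb T}f(J(x))\cdot S(x)\,dx,\qquad f\in C^\infty(\mathcal E;\mathbb C^3).$$
It is bounded and continuous on $X/\mathbb T$. We call it *polynomial* if $f$ is a polynomial in the entries of $J$ and their conjugates.

**Lemma 6.** *To each observable $F$ one can assign a bounded continuous function $\dot F$ on $X/\mathbb T$ so that the following hold.*

*(a) Every weak solution of (SM) satisfies*
$$F(S(t))-F(S(0))=\int_0^t\dot F(S(s))\,ds. \tag{11}$$

*(b) If $F$ is polynomial, (9) holds with $F,\dot F$ in place of $W_A,Q_A$.*

*(c) If $\mu(z)>1$ for $S_0$, there is an observable $F^\sharp$ with $F\circ B_z=F^\sharp$ and $\dot F\circ B_z=\dot F^\sharp$ on $\operatorname{Iso}(S_0)$.*

*(d) Countably many polynomial observables separate the reduced elements of $X/\mathbb T$.*

*Proof.* Consider first a smooth solution, and put $\xi=S\times S_x$. Differentiating $M_x=[U,M]$ and $M_t=[V,M]$ in $\lambda$ gives
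$$J_x=\mathcal L_SJ,\qquad J_t=\mathcal L_\xi J+\mathcal L'_SJ,$$
where $\mathcal L_e,\mathcal L'_e\in\operatorname{End}\mathcal E$ depend linearly on $e\in\mathbb R^3$. Since $S_t=\xi_x$,
$$\frac{dF}{dt}=\int df[\mathcal L_\xi J]\cdot S-df[\mathcal L_SJ]\cdot\xi+df[\mathcal L'_SJ]\cdot S\ dx.$$
The first two terms are bilinear and antisymmetric in $(\xi,S)$. They therefore equal $\beta(J)\cdot(\xi\times S)=\beta(J)\cdot S_x$, where $\beta$ is smooth and linear in $df$. Integrating by parts, we find $dF/dt=\dot F$ with
$$\dot F(S):=\int\big(df[\mathcal L'_SJ]-d\beta[\mathcal L_SJ]\big)\cdot S\,dx.$$
This expression is continuous on $X/\mathbb T$. It is bounded by a constant times the $C^2$ norm of $f$ on the ball.

(a), (b). Consider the linear span of the entries of $M_A(x)$, over all constant $A$. It contains $1$ and is closed under conjugation. It is closed under products, by taking $A_1\otimes1+1\otimes A_2$. It contains the entries of $J$, by taking $A(e)=\frac12(\lambda+\mathsf n)\otimes\hat e$ with $\mathsf n$ a nilpotent Jordan block.

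Hence a polynomial observable is a linear combination of terms
$$\int\operatorname{tr}\big(M_AA'(S)\big)\,dx=\partial_\epsilon\big|_{\epsilon=0}W_{A+\epsilon A'}$$
with $A,A'$ constant. Both $W_{A+\epsilon A'}$ and $Q_{A+\epsilon A'}$ are entire in $\epsilon$ and locally bounded, uniformly on $X$. Cauchy's formula transfers (3) and (9) to $F$, with the corresponding combination of the terms $\partial_\epsilon Q_{A+\epsilon A'}$ in place of $\dot F$.

That combination is continuous. It equals $\dot F$ at smooth $S$, because smooth solutions are weak solutions, and so it equals $\dot F$ everywhere. This proves (a) and (b) for polynomial $F$. Approximating $f$ in $C^2$ proves (a) in general.

(c) Let $\mathcal U=\{S\in X:|\Delta(z;S)-\Delta(z;S_0)|<\epsilon\}$ with $\epsilon$ small. This set is open and invariant under the smooth flow. For $S\in\mathcal U$, the matrices $M(x;z)$ lie in a compact set of matrices with eigenvalues of different moduli. So $v(x)$ is a smooth function of $M(x;z)$.

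By (7), $B_zS$ is linear in $S$, with coefficients polynomial in $v$. Also $\tilde M=gM\operatorname{adj}(g)/\det g$, and $\det g$ is a fixed polynomial with simple zeros. Hence the $k$-jets of $\tilde M$ on $\Lambda$ are polynomials in $v$ and in the $(k+1)$-jets of $M$ on $\Lambda$.

Thus $F\circ B_z$ agrees on $\mathcal U$ with an observable $F^\sharp$. Differentiating along smooth solutions and using Lemma 4(b) gives $\dot F\circ B_z=\dot F^\sharp$ at the smooth points of $\mathcal U$. By continuity this holds on all of $\mathcal U$.

(d) Let $S_1,S_2$ be reduced and not translates of each other. Let $J_i(x)$ be the full Taylor sequence of $M_i(x;\cdot)$ at $0$, with the product topology. By Lemma 2(b), the compact sets $J_1(\mathbb T)$ and $J_2(\mathbb T)$ are disjoint. By the same lemma, $J_1(x)=J_1(y)$ only if $x-y$ is a period of $S_1$.

Choose a mollification $\varphi$ of $S_1$ with $\int\varphi\cdot S_1>0$. Then $\varphi=f\circ J_1$ for a continuous $f$ on $J_1(\mathbb T)$. Set $f=0$ on $J_2(\mathbb T)$. By Stone–Weierstrass, some polynomial observable with $\Lambda=\{0\}$ separates $S_1$ from $S_2$. Hence one of the countably many monomial observables does. ∎

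## 5. Proof of Theorem A

Normalize the observables $F_1,F_2,\dots$ of Lemma 6(d) so that $|F_i|,|\dot F_i|\le2^{-i}$, and put
$$d_*(S,S')=\sum_i|F_i(S)-F_i(S')|.$$
On any compact set of reduced elements of $X/\mathbb T$, this is a metric inducing the given topology. Call a Borel path *admissible* if it satisfies (11) for all observables. Weak solutions are admissible, and admissible paths are 1-Lipschitz for $d_*$.

For $A(e)=\frac\lambda2\hat e$, the matrix $\Phi(S)$ is a multiple of $\hat S$. So $\omega_A'\cdot S$ is a multiple of $\operatorname{tr}([\hat S,M]\hat S)=0$, and $Q_A=0$. Thus *every weak solution conserves $\Delta$*.

**Uniqueness.** A weak solution with reduced datum $S_0$ stays in the compact set $K=\operatorname{Iso}(S_0)/\mathbb T$. Fix $t>0$. Let $z\to\infty$ in $\Sigma_+$ along a sequence with $\delta_z(S_0)\to0$, and put $n=\lfloor t/h\rfloor$.

By Lemma 6(c) and induction, every path $s\mapsto B_z^kS(s)$ is admissible. All these paths lie in $K$, so they share one modulus of continuity. For polynomial $F$, Lemma 6(b) and (11) give
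$$F(B_z^{k+1}S(s))=F(B_z^kS(s))+h\dot F(B_z^kS(s))+o(h),$$
$$F(B_z^kS(s+h))=F(B_z^kS(s))+h\dot F(B_z^kS(s))+o(h).$$
Both errors are uniform in $k$ and $s$, because $\delta_z$ is constant on $K$ and $\dot F$ is uniformly continuous on $K$.

Subtract the two identities, take $s=(n-k-1)h$, and sum over $0\le k<n$. The sum telescopes to
$$F(B_z^nS_0)-F(S(nh))=o(1).$$
Therefore
$$S(t)=\lim B_z^{\lfloor t/h\rfloor}S_0\quad\text{in }X/\mathbb T. \tag{12}$$
The right side depends only on $S_0$, which proves uniqueness. For $t<0$ use $\Sigma_-$.

**Existence and continuous dependence.** Let $S^n$ be global weak solutions whose reduced data converge to $S_0$. By Lemma 3, the set
$$\operatorname{Iso}(S_0)\cup\bigcup_n\operatorname{Iso}(S^n(0))$$
is compact and consists of reduced elements. The paths $S^n$ are 1-Lipschitz for $d_*$. By Arzelà–Ascoli, every subsequence has a further subsequence converging locally uniformly. The limit satisfies (3), since $W_A$ and $Q_A$ are continuous. By uniqueness, the whole sequence converges.

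Taking smooth $S^n$ proves existence. Parts 1 and 2 follow.

**The position of the curve.** The tangent of a weak solution of (VF) is a weak solution of (SM). It remains to determine the mean $c(t)\in\mathbb R^3$ of $\gamma(t)$.

By Lemma 2(a), $\Delta$ is not constant. Fix $\lambda$ with $\Delta'(\lambda)\ne0$. For $i=1,2,3$, consider the connection $A^\epsilon_y(e)=\frac12(\lambda+\epsilon y_i)\hat e$. Let $\Xi_i$ and $\dot\Xi_i$ be the derivatives of $W_{A^\epsilon}$ and $Q_{A^\epsilon}$ at $\epsilon=0$. They are continuous on $\mathcal C/\mathbb T$.

Translating the curve by $c$ has the same effect as replacing $\lambda$ by $\lambda+\epsilon c_i$. Since $Q_{A^0}=0$ for every $\lambda$,
$$\Xi(\gamma+c)=\Xi(\gamma)+\Delta'(\lambda)c,\qquad\dot\Xi(\gamma+c)=\dot\Xi(\gamma).$$
Let $\gamma^\circ(t)$ be the mean-zero primitive of $S(t)$. Differentiating (3) in $\epsilon$ gives
$$\Delta'(\lambda)\,c(t)=\Xi(\gamma_0)-\Xi(\gamma^\circ(t))+\int_0^t\dot\Xi(\gamma^\circ(s))\,ds.$$
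Together with parts 1 and 2, this proves uniqueness, continuity and continuous dependence. It also shows that classical solutions with data converging to $\gamma_0$ converge in $\mathcal C/\mathbb T$, locally uniformly in time. Their limit satisfies (3). ∎

**Remark (backtracking).** The doubled segment $\gamma_0(x)=|x|e_3$, $|x|\le\pi$, has no weak solution that is continuous at $t=0$.

Indeed, along such a solution $\Delta\equiv2$. As $M$ is unitary for imaginary $\lambda$, this forces $M\equiv1$. The proof of Lemma 1(c) then shows that $d(0,\cdot)$ is a height function on $[0,L]$. By [HL], all polynomial line integrals over $\gamma(t)$ vanish. Identity (4) with $\operatorname{curl}Y=(-y_1,0,y_3)$ gives $\int(S_3^2-S_1^2)\,dx=0$ for almost every $t$. At $t=0$ this integral equals $L$.

## 6. Proof of Theorem B

For $S\in H^{1/2}$, the distribution $S\times S_x$ is defined by $\langle S\times S_x,\varphi\rangle=\langle S_x,\varphi\times S\rangle$. This is a bounded quadratic map $H^{1/2}\to H^{-1}$. A distributional solution in $L^2_{\rm loc}H^{1/2}$ therefore has a representative that is weakly continuous in $L^2$. We always use this representative. It satisfies $|S(t)|\le1$ for every $t$, with equality for almost every $t$.

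Put $\Omega_S(r)=\|\min(1,r|\partial_x|)S\|_2$.

**Lemma 7.** *Let $\mathcal K\subset H^{1/2}(\mathbb T;\mathbb S^2)$ be compact. Its elements are reduced. There is $r_0>0$ such that*
$$\Omega_{\tilde S}(r)\le C\,\Omega_S(r)\qquad\text{for }S\in\mathcal K,\ \tilde S\in\operatorname{Iso}(S),\ r\le r_0,$$
*with $C$ absolute.*

*Proof.* The mean oscillation of $S$ on an interval $I'$ is at most
$$\Big(\iint_{I'\times I'}\frac{|S(x)-S(y)|^2}{|x-y|^2}\,dx\,dy\Big)^{1/2}.$$
Its supremum $\epsilon(r)$ over $S\in\mathcal K$ and $|I'|=2r$ therefore tends to $0$ with $r$. Put
$$\kappa=1/r,\qquad\bar S(x)=\kappa\int_x^{x+r}S,\qquad\eta=|S-\bar S|+|\tau_rS-S|.$$
Then
$$|\bar S|\ge1-3\epsilon(r),\qquad\kappa\int_x^{x+r}\eta\le C\epsilon(r),\qquad\|\eta\|_2\le C\Omega_S(r).$$
For all small $r$ we have $|\bar S|\ge\frac12$. So the primitive of $S$ is locally injective, and $S$ is reduced. The unit field $u=\bar S/|\bar S|$ satisfies $\kappa|S-u|+|u'|\le2\kappa\eta$.

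Solve (7) on $[0,\infty)$ with $z=\kappa$ and $v(0)=u(0)$. With $f=u\cdot v$,
$$f'=\kappa(1-f^2)+\kappa(S-u)\cdot(u-fv)+u'\cdot(v-fu).$$
Let $D=|u-v|$, so that $DD'=-f'$ and $1-f^2=D^2(1-D^2/4)$. As long as $D\le1$, we get $D'\le-\frac\kappa2D+2\kappa\eta$. Hence
$$D(x)\le2\kappa\int_0^xe^{-\kappa(x-y)/2}\eta(y)\,dy\le C\epsilon(r).$$
For small $r$ this bound persists for all $x\ge0$. Young's inequality gives $\|S-v\|_{L^2(0,nL)}^2\le36n\|\eta\|_2^2$. By (7),
$$\tfrac4\kappa\log\|M(0;\kappa)^n\|\ge2nL-36n\|\eta\|_2^2.$$
Letting $n\to\infty$ yields $\delta_\kappa(S)\le C\Omega_S(r)^2$, which is less than $2L$ for small $r$.

Finally, let $\tilde v$ be the periodic field $v_\kappa$ of $\tilde S$. By (8),
$$\Omega_{\tilde S}(r)\le\|\tilde S-\tilde v\|_2+r\|\tilde v'\|_2\le2\delta_\kappa(\tilde S)^{1/2}=2\delta_\kappa(S)^{1/2}.\qquad∎$$

**Distributional solutions are weak solutions.** If two uniformly bounded sequences converge in $H^{1/2}$, so does their product. This follows from dominated convergence in the double integral above.

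Let $S^\epsilon=\vartheta_\epsilon*S$, with $\vartheta_\epsilon$ an even mollifier in $x$. Fix a constant connection $A$, and let $\omega^\epsilon$ be $\omega_A$ computed for $S^\epsilon$. The map $t\mapsto S^\epsilon$ is absolutely continuous with values in every $C^k$. By (2),
$$\frac d{dt}W_A(S^\epsilon)=\big\langle S_x,\ [\vartheta_\epsilon*(S^\epsilon\times\omega^\epsilon)]\times S\big\rangle.$$
The right side is bounded by $C\|S(t)\|_{H^{1/2}}^2$. For almost every $t$ we have $\omega^\epsilon\to\omega_A$ in $H^1$, so the right side converges to
$$\langle S_x,\ \omega_A-(\omega_A\cdot S)S\rangle.$$
For $f\in H^{1/2}\cap L^\infty$,
$$\langle S_x,fS\rangle=\tfrac12\lim\langle\partial_x|S^\epsilon|^2,f\rangle=0,$$
because $|S^\epsilon|^2\to1$ in $H^{1/2}$. The limit is therefore $Q_A(S)$, and (3) holds for all $t$.

In particular $\Delta$ is conserved. Since $S_0$ is reduced, (5) and Lemma 2(a) force $\|S(t)\|_1\ge L$. So $S(t)\in X$ for every $t$, and $S$ defines a weak solution.

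**Uniqueness.** Let $S_1,S_2$ be distributional solutions with datum $S_0$. By Theorem A, $S_2(t)=\tau_{c(t)}S_1(t)$ for some function $c$ with $c(0)=0$.

If $S_1$ has period $L/n$ at one time, it has this period at all times. To see this, approximate by smooth data of that period and apply Theorem A. So the greatest common divisor $n_0$ of the Fourier support of $S_1(t)$ is independent of $t$.

Let $u_i(t)$ be the $k$-th Fourier coefficient of $S_i(t)$. These functions are absolutely continuous. We have $u_2=e^{ikc}u_1$, and the equation gives $u_2'=e^{ikc}u_1'$ almost everywhere. Near any time where $u_1\ne0$, the function $e^{ikc}$ is thus absolutely continuous with zero derivative.

At each time, $n_0$ is an integer combination of finitely many such $k$. Hence $e^{in_0c}$ is locally constant, and so equals $1$. This means $S_2=S_1$.

**Existence and continuity.** Let $\frac12\le s<1$. By Plancherel, a subset of $X$ is precompact in $H^s$ exactly when
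$$\int_0^\epsilon\Omega_S(r)^2r^{-2s-1}\,dr\to0\quad\text{uniformly as }\epsilon\to0.$$
By Lemma 7, solutions whose data converge in $H^s$ therefore remain in one compact subset of $H^s$. Their time derivatives are bounded in $H^{-2}$. Arzelà–Ascoli and uniqueness show that they converge in $H^s$, locally uniformly in time, to a distributional solution. Smooth maps are dense in $H^s(\mathbb T;\mathbb S^2)$, so all the claims follow for $s<1$.

For $s=1$, smooth approximation gives $\|S_x(t)\|_2\le\|S_x(0)\|_2$. Solving backward from time $t$ and using uniqueness gives equality. Conservation of this norm upgrades continuity in $H^{1/2}$ to continuity in $H^1$. ∎

## 7. Proof of Theorem C

Let $S_0$ be a reduced $m$-gon with vertices at the multiples of $s=2\pi/m$, and let $K=\operatorname{Iso}(S_0)$. Write $\cong$ for equality up to a constant rotation. We may assume $t\neq0$.

Let $P_j=\frac12(1+\hat S_0)$ on the $j$-th side. As $a\to\infty$, uniformly in $b$,
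$$e^{-zL/2}\Delta(z)\to\operatorname{tr}(P_m\cdots P_1).$$
The limit has modulus $\prod\cos(\rho_j/2)$, where the $\rho_j$ are the exterior angles. This is positive because no corner reverses direction. Hence
$$\delta_z\le C/a\quad\text{on }K,\text{ for all large }a. \tag{13}$$

**Step 1: the Galilean transformation.** For $Y\in K$, put $u(x)=T(x,0;im)\in SU(2)$ and define $GY$ by $\widehat{GY}=u^{-1}\hat Yu$. Its transfer matrix is
$$u(y)^{-1}T(y,x;\lambda+im)u(x). \tag{14}$$

For $S_0$, each full side contributes the factor $e^{i\pi\hat S_0}=-1$ to $u$. So $GS_0=S_0$ and $\Delta(im)=2(-1)^m$. For every $Y\in K$, unitarity then gives $u(L)=(-1)^m$. Hence $GY$ is periodic, and (14) shows that $G$ maps $K$ continuously to itself. Up to $\cong$, it commutes with translations and rotations.

Put $z'=z-im$. By (14), the gauge matrix of $B_{z'}$ at $GY$ is $u^{-1}g(im)^{-1}g(\lambda+im)u$, where $g$ is that of $B_z$ at $Y$. By Lemma 4(a), the transfer matrices of $GB_zY$ and $B_{z'}GY$ are conjugate by $g(0;im)$, which is a multiple of a unitary matrix. Therefore
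$$GB_z^nS_0\cong B_{z'}^nS_0. \tag{15}$$

**Step 2: comparing $B_{z'}$ with $B_z$.** Let $z\to\infty$ in $\Sigma_\pm$, according to the sign of $t$. For $Y\in K$, let $v=v_z$, $w=v_{z'}$ and $D=|v-w|$. Differentiating $v\cdot w$ by (7) gives
$$D'\le\Big(-a+\tfrac a4\big(|Y-v|^2+|Y-w|^2\big)\Big)D+m|Y-w|.$$
By (8) and (13), the second term in the bracket has bounded integral over a period. Gronwall's inequality over one period gives
$$D(y)\le Ce^{-aL}+C\int_{y-L}^ye^{-a(y-x)}|Y-w|\,dx.$$
Thus $\|v-w\|_2=O(a^{-3/2})$.

Put $\epsilon=\ell(z)-\ell(z')=2mh+O(a^{-3})$. Then
$$B_{z'}Y-B_zY=\partial_x\big(\epsilon w+\ell(z)(v-w)\big),\qquad\|w-B_zY\|_2=O(a^{-1/2}).$$
It follows that, uniformly on $K$,
$$\|B_{z'}Y-\tau_\epsilon B_zY\|_{H^{-2}}=O(a^{-5/2}).$$
The maps $B_z$, $B_{z'}$ and $\tau_\epsilon$ commute and preserve $K$, and $\tau_\epsilon$ is an isometry. Telescoping over $n=\lfloor t/h\rfloor=O(a^2)$ steps gives
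$$\|B_{z'}^nS_0-\tau_{n\epsilon}B_z^nS_0\|_{H^{-2}}=O(a^{-1/2}),\qquad n\epsilon\to2mt.$$

Along a subsequence, $B_z^nS_0$ converges in $L^2$ to some $Y\in K$. By (12), $Y$ represents $S(t)$. By (15),
$$GY\cong\tau_{2mt}Y. \tag{16}$$

**Step 3: if $G^kY\cong Y$, then $Y$ is an $mk$-gon.** Put $\nu=mk$. By (14), the hypothesis means that $w(x)=T(x,0;i\nu)R$ commutes with $\hat Y(x)$ almost everywhere, for some $R\in SU(2)$.

On the open set $\{w\ne\pm1\}$, write $w=\cos\varphi+i\sin\varphi\,\hat e$ with $0<\varphi<\pi$ and $|e|=1$. Commutation gives $Y=\pm e$. The equation $w'=\frac{i\nu}2\hat Yw$ then gives $e'=0$ and $\varphi'=\pm\nu/2$, with the same sign.

On each component the curve thus moves along a line. A non-monotone path in a line has a tree-like subarc, so the sign is constant. Hence $Y$ is constant on the component, and the component has length exactly $2\pi/\nu$.

The set $\{w=\pm1\}$ is null, since $w'\ne0$ almost everywhere. So the components tile the line, which proves the claim.

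If $t=\pi p/(mq)$, then (16) gives $G^qY\cong\tau_{2\pi p}Y=Y$. This proves part 1.

**Step 4: the regular polygon.** Place it in the plane orthogonal to $e_3$, so that $\hat S_0(x+s)=R\hat S_0(x)R^{-1}$ with $R=e^{-i\pi\sigma_3/m}$. The map $B_z$ preserves this symmetry, and $g(x+s)=Rg(x)R^{-1}$. Hence $Y$ has the same symmetry, and
$$\operatorname{tr}\big(R^{-1}T(x+s,x;\lambda)\big) \tag{17}$$
is the same for $Y$ as for $S_0$. This trace is independent of $x$.

Write $2mt=sp'/q'$, where $\gcd(p',q')=1$. By (16), $G^{q'}Y\cong\tau_{p's}Y\cong Y$. So $Y$ is an $mq'$-gon. Denote its vertices by $x_j=x_0+js/q'$ and its value on $(x_j,x_{j+1})$ by $Y_j$.

Choose parallel frames $E_j\in SU(2)$, meaning
$$\hat Y_j=E_j\sigma_3E_j^{-1},\qquad E_{j-1}^{-1}E_j=\exp\frac12\begin{pmatrix}0&-\bar\psi_j\\ \psi_j&0\end{pmatrix},$$
where $|\psi_j|=\rho_j<\pi$ is the exterior angle at $x_j$. The Hasimoto variable of the polygon is $\psi=\sum_j\psi_j\delta_{x_j}$, with $\delta_{x_j}$ the Dirac mass. It is defined up to a constant phase.

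The symmetry gives $E_{j+q'}=RE_je^{i\beta\sigma_3}$ with $\beta$ independent of $j$. Multiply (17) by $e^{-\lambda s/2}$ and let $\lambda\to+\infty$, both for $Y$ and for $S_0$. Each side contributes the projection onto the first column of $E_j$, and consecutive first columns have inner product $\cos(\rho_j/2)$. We obtain
$$e^{i\beta}\prod_{j=1}^{q'}\cos(\rho_j/2)=\cos(\pi/m). \tag{18}$$
So $e^{i\beta}=1$, and $\psi$ has period $s$.

The matrices $u(x)^{-1}E_je^{imx\sigma_3/2}$ are constant on the sides and form parallel frames for $GY$. They show that $GY$ has Hasimoto variable $e^{imx}\psi$. Thus (16) becomes
$$e^{imx}\psi=c\,\tau_{2mt}\psi,\qquad|c|=1.$$
In particular $\rho_j$ has the coprime periods $p'$ and $q'$, so it is constant. By (18), $\cos^{q'}(\rho/2)=\cos(\pi/m)$, and therefore $\rho>0$.

Finally, write $\psi=\sum_k c_ke^{imkx}$. The last relation says that $c_{k-1}=c\,e^{2im^2kt}c_k$. Hence $c_k=c_0e^{ik\alpha}e^{-im^2k^2t}$ for some real $\alpha$. This proves part 2. ∎

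## References

[AA] S. C. Anco, E. Asadi, *Hasimoto variables, generalized vortex filament equations, Heisenberg models and Schrödinger maps arising from group-invariant NLS systems*, J. Geom. Phys. 144 (2019).

[BLPT] G. Bor, M. Levi, R. Perline, S. Tabachnikov, *Tire tracks and integrable curve evolution*, arXiv:1705.06314.

[BV] V. Banica, L. Vega, *Turbulent solutions of the binormal flow and the 1D cubic Schrödinger equation*, arXiv:2412.14013.

[CH] F. Chamizo, F. de la Hoz, *Regular polygonal vortex filament evolution and exponential sums*, arXiv:2403.17758.

[CSU] N.-H. Chang, J. Shatah, K. Uhlenbeck, *Schrödinger maps*, Comm. Pure Appl. Math. 53 (2000).

[HKV] B. Harrop-Griffiths, R. Killip, M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi 12 (2024).

[HL] B. Hambly, T. Lyons, *Uniqueness for the signature of a path of bounded variation and the reduced path group*, Ann. of Math. 171 (2010).

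[Ho] T. Hoffmann, *Discrete Hashimoto surfaces and a doubly discrete smokering flow*, arXiv:math/0007150.

[HV] F. de la Hoz, L. Vega, *Vortex filament equation for a regular polygon*, Nonlinearity 27 (2014).

[JS1] R. L. Jerrard, D. Smets, *On Schrödinger maps from $T^1$ to $S^2$*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

[JS2] R. L. Jerrard, D. Smets, *On the motion of a curve by its binormal curvature*, J. Eur. Math. Soc. 17 (2015).

[KV] R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).

[Me] F. Medwed, *Recovering the length of a path from its signature*, arXiv:2611.08030.

[NSVZ] A. Nahmod, J. Shatah, L. Vega, C. Zeng, *Schrödinger maps and their associated frame systems*, Int. Math. Res. Not. (2007).

[PSW] U. Pinkall, B. Springborn, S. Weissmann, *A new doubly discrete analogue of smoke ring flow and the real time simulation of fluid flow*, arXiv:0708.0979.

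[SSB] P.-L. Sulem, C. Sulem, C. Bardos, *On the continuous limit for a system of classical spins*, Comm. Math. Phys. 107 (1986).

[ZGT] Y. Zhou, B. Guo, S. Tan, *Existence and uniqueness of smooth solution for system of ferromagnetic chain*, Sci. China Ser. A 34 (1991).
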